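\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rkintro}{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\FP}{\mathrm{FP}}

\begin{document}

\title[Commutator blueprints of arbitrary type]{Commutator blueprints of arbitrary type and finite presentability of groups of Kac--Moody type}
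\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Weyl-invariant commutator blueprints are faithful for every Coxeter type. This extends a theorem of Bischof for type $(4,4,4)$, and it yields continuum many $2$-spherical groups of Kac--Moody type over $\FF_2$ in every rank at least $3$. We also show that none of these groups is finitely presented, and we prove the conjecture that a Kac--Moody group over a finite field is never finitely presented unless it is $2$-spherical.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation and goals}

Groups of Kac--Moody type are described by the RGD-systems of Tits \cite{Ti92}. Which commutation relations between root groups can occur in such a system? For root groups of order $2$, Bischof \cite{BiRGD} encodes the candidates as \emph{commutator blueprints}. A blueprint of type $(W,S)$ provides finite groups $U_w$, $w\in W$. He shows that it is \emph{integrable}, meaning that it comes from an RGD-system, exactly when it is Weyl-invariant and \emph{faithful}. The latter means that every $U_w$ embeds into the direct limit of these groups.

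Weyl-invariance can be read off from the relations, so the obstacle is faithfulness. It is automatic if $W$ is finite or if all labels $m_{st}$ are infinite \cite{BiRGD}. The main theorem of \cite{BiUnc} establishes it for Weyl-invariant blueprints of type $(4,4,4)$. Remark~1 of that paper asks for further types, and suggests $(6,6,6)$ and the higher rank diagrams with all labels $4$. Our first goal is to settle all types at once. Our second goal is to extend the applications in \cite{BiUnc} to exotic groups and to finite presentability.

\subsection*{Main result}

\begin{thmintro}\label{A}
(See Corollary~\ref{cor:faithful}) Every locally Weyl-invariant commutator blueprint, of any type, is faithful.
\end{thmintro}

Thus faithfulness can be deleted from Bischof's criterion.

\begin{thmintro}\label{B}
A commutator blueprint of any type is integrable if and only if it is Weyl-invariant.
\end{thmintro}

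\begin{rkintro}
The proof for type $(4,4,4)$ in \cite{BiUnc,BiTree} builds the direct limit from iterated tree products. It depends on the fact that the simple root groups of $B_2(2)$ do not generate the unipotent subgroup. We regard the groups $U_w$ as a complex of groups over the Davis complex and show that it is non-positively curved. The conclusion then comes from the developability theorem of Gersten--Stallings and Bridson--Haefliger \cite{BH99}. Complexes of groups have been used before to construct buildings and groups acting on them; see for instance \cite{GP01}.
\end{rkintro}

\subsection*{Consequences}

A \emph{heavy triangle} in $(W,S)$ is a set of three generators whose three labels are finite, are at least $3$, and are not $(3,3,3)$ or $(3,3,4)$ in any order.

\begin{thmintro}\label{C}
(See Theorem~\ref{thm:many}) Suppose that $m_{st}\in\{3,4,6\}$ for all $s\neq t\in S$ and that $(W,S)$ contains a heavy triangle. Then there are $2^{\aleph_0}$ pairwise non-isomorphic finitely generated groups admitting an RGD-system of type $(W,S)$ over $\FF_2$.
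\end{thmintro}

This includes type $(4,4,4)$, treated in \cite{BiUnc}, and both families suggested there. The configurations of roots behind Theorem~\ref{C} also obstruct finite presentability. That argument is geometric and does not need Theorem~\ref{B}, so it works for arbitrary finite root groups.

\begin{thmintro}\label{D}
(See Section~\ref{sec:fin}) Let $\mc D=(G,(U_\alpha)_{\alpha\in\Phi})$ be an RGD-system of type $(W,S)$ with finite root groups. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item $(W,S)$ is not $2$-spherical.
\item $\mc D$ is over $\FF_2$ and $(W,S)$ contains a heavy triangle.
\item There is a heavy triangle $\{r,s,t\}$ with $m_{rs},m_{st}\geq4$ such that $U_{\alpha_s}$ and $U_{\alpha_t}$ do not generate the group $\langle U_\gamma\mid\gamma\in[\alpha_s,\alpha_t]\rangle$.
\end{enumerate}
Then $G$ is not of type $\FP_2$, and hence not finitely presented. Moreover, $U_+$ is not finitely generated.
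\end{thmintro}

\begin{rkintro}
For Kac--Moody groups over finite fields, the failure of finite presentability in case (a) is the conjecture studied by Abramenko and Gates \cite{AG19}. Using a theorem of Gandini, they proved it for two classes of diagrams, which cover rank $3$. In case (b) it was known for Kac--Moody groups of type $(4,4,4)$ \cite{BiUnc}. Whether some other group of that type over $\FF_2$ is finitely presented is asked in \cite[Remark~3]{BiUnc}; the answer is no. Earlier cases of the statement on $U_+$ appear in \cite{Ab96,Ab04,AG19,BiUnc}. Marchionna \cite{Ma26} gives a current account of the subject and proves positive results for large root groups.
\end{rkintro}

Together with the positive result of Abramenko and M\"uhlherr \cite{AM97}, this gives a complete answer when all labels are at least $4$. In particular, finite presentability of $2$-spherical Kac--Moody groups can also fail over $\FF_3$.

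\begin{corintro}\label{E}
Let $G$ be a split Kac--Moody group over $\FF_q$ with $|S|\geq3$ and $m_{st}\geq4$ for all $s\neq t$. Then $G$ is finitely presented if and only if either $q\geq4$ and all labels are finite, or $q=3$ and all labels are $4$.
\end{corintro}

\begin{rkintro}
Theorems~\ref{C} and~\ref{D} say nothing about $2$-spherical diagrams without heavy triangles, such as $(3,3,4)$ or $(2,4,6)$.
\end{rkintro}

\subsection*{Overview}

Section~\ref{sec:prel} lists the facts we quote. Section~\ref{sec:blue} determines the local structure of a blueprint, and Section~\ref{sec:main} proves Theorems~\ref{A} and~\ref{B}. In Section~\ref{sec:exp} we find walls such that the walls crossing them essentially avoid a whole half-space. We use these in Section~\ref{sec:ex} to deform commutation relations, and in Section~\ref{sec:fin} to prove Theorem~\ref{D}.

\section{Preliminaries}\label{sec:prel}

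Our reference for buildings, twin buildings and RGD-systems is \cite{AB08}.

\subsection*{Coxeter systems and roots}

Let $(W,S)$ be a Coxeter system of finite rank, with length function $\ell$ and labels $m_{st}$. For $J\subseteq S$ put $W_J=\langle J\rangle$. If $W_J$ is finite, then $J$ and the residues $wW_J$ are called \emph{spherical}, and $r_J$ is the longest element of $W_J$. We write $w\preceq w'$ if $\ell(w)+\ell(w^{-1}w')=\ell(w')$.

Roots are half-spaces of $W$, that is, translates of the sets $\alpha_s=\{w\mid\ell(sw)>\ell(w)\}$. They form the set $\Phi$, and $\Phi_+$ consists of those containing $1$. A root $\alpha$ has complement $-\alpha$ and reflection $r_\alpha$. Its \emph{wall} is the set of panels stabilized by $r_\alpha$. It \emph{cuts} a residue $R$ if $R$ meets both $\alpha$ and $-\alpha$. Let $\Phi_J$ be the set of roots cutting $W_J$, and $\Phi_J^+=\Phi_J\cap\Phi_+$. If $|J|=1$, or if $J=\{s,t\}$ with $m_{st}$ even, then $r_J\beta=-\beta$ for all $\beta\in\Phi_J$.

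Put $\Phi(a,b)=\{\gamma\in\Phi\mid a\in\gamma,\ b\notin\gamma\}$ and $\Phi(w)=\Phi(1,w)$. A pair $\{\gamma,\delta\}$ is \emph{prenilpotent} if it lies in some $\Phi(a,b)$. In that case
\[ [\gamma,\delta]=\{\xi\in\Phi\mid\gamma\cap\delta\subseteq\xi\subseteq\gamma\cup\delta\},\qquad(\gamma,\delta)=[\gamma,\delta]\setminus\{\gamma,\delta\}. \]
A minimal gallery $\Gamma$ from $a$ to $b$ defines a total order $\leq_\Gamma$ on $\Phi(a,b)$, in which $(\gamma,\delta)$ lies between $\gamma$ and $\delta$. A subset $\Psi$ of some $\Phi(a,b)$ is \emph{closed} if $(\gamma,\delta)\subseteq\Psi$ for all $\gamma,\delta\in\Psi$. The sets $\Phi(a,b)$, $[\gamma,\delta]$ and $(\gamma,\delta)$ are closed, and a closed set stays closed when its last root is removed.

We also view roots as unit vectors of the geometric representation, whose bilinear form is given by $(\alpha_s|\alpha_t)=-\cos(\pi/m_{st})$. Call $\gamma$ and $\delta$ \emph{linked} if $r_\gamma r_\delta$ has finite order. For $\Omega\subseteq\Phi$, let $L(\Omega)$ be the set of roots linked to some element of $\Omega$. The following facts are standard; see \cite[Chapter~4]{BB05} and \cite[Section~2]{BiCon}.
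\begin{enumerate}[label=(R\arabic*)]
\item Roots $\gamma\neq\pm\delta$ are linked if and only if $|(\gamma|\delta)|<1$. In this case the four sets $(\pm\gamma)\cap(\pm\delta)$ are non-empty, and some spherical residue of rank $2$ is cut by all roots in $[\gamma,\delta]$. If $\gamma$ and $\delta$ are not linked, exactly one of the four sets is empty.
\item There is $\varepsilon>0$ such that $(\gamma|\delta)=0$ or $|(\gamma|\delta)|\geq\varepsilon$ for all $\gamma,\delta\in\Phi$.
\end{enumerate}
For $\alpha\subsetneq\beta$ put $d(\alpha,\beta)=\min\{\ell(a^{-1}b)\mid a\in\alpha,\ b\notin\beta\}$. This number is $W$-invariant, and it is at least the number of roots $\xi$ with $\alpha\subseteq\xi\subseteq\beta$.

\begin{lemma}\label{lem:interval}
Let $R$ be a spherical residue and $\{\gamma,\delta\}$ a prenilpotent pair. If $R\subseteq\gamma$ and $R\cap\delta\neq\emptyset$, then every root in $(\gamma,\delta)$ contains $R$. In particular, if $J$ is spherical, $\gamma,\delta\in\Phi_+$ and $(\gamma,\delta)\cap\Phi_J\neq\emptyset$, then $\gamma,\delta\in\Phi_J^+$.
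\end{lemma}
\begin{proof}
A root $\xi\in(\gamma,\delta)$ contains $R\cap\delta$, which is all or half of $R$. If $\xi$ cuts $R$, then $R\cap\xi$ is half of $R$, so $R\cap\xi=R\cap\delta$. The walls of $\xi$ and $\delta$ then share a panel and $\xi=\delta$, a contradiction.
\end{proof}

\subsection*{Twin buildings and root group data}

Let $\mc D=(G,(U_\alpha)_{\alpha\in\Phi})$ be an RGD-system. Its labels lie in $\{2,3,4,6,8,\infty\}$. It is \emph{over $\FF_2$} if $U_\alpha=\{1,u_\alpha\}$ has order $2$ for all $\alpha$. Write $U_\Psi=\langle U_\alpha\mid\alpha\in\Psi\rangle$, $U_w=U_{\Phi(w)}$, $U_+=U_{\Phi_+}$ and $H=\bigcap_\alpha N_G(U_\alpha)$. The group $G$ acts on a thick twin building $(\Delta_+,\Delta_-,\delta_*)$, whose standard twin apartment consists of the chambers $wc_\pm$. We use the following facts from \cite[Sections~5.8 and~6.3, Chapter~8]{AB08}. They also hold with the signs exchanged.
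\begin{enumerate}[label=(T\arabic*)]
\item For closed $\Psi\subseteq\Phi(a,b)$, the product map $\prod_{\gamma\in\Psi}U_\gamma\to U_\Psi$ is bijective in each order $\leq_\Gamma$. The group $U_+$ is presented by its root groups and the commutation relations of prenilpotent pairs (a theorem of Tits, see \cite[Theorem~8.85]{AB08}).
\item $G$ is transitive on opposite pairs in $\Delta_+\times\Delta_-$, and $(c_+,c_-)$ has stabilizer $H$. The chambers $y$ with $\delta_*(c_+,y)=w$ form the orbit $U_+wc_-$, and the stabilizer of $wc_-$ in $U_+$ is $U_w$. The $s$-panel of $wc_-$ is $\{wsc_-\}\cup U_{w\alpha_s}wc_-$.
\item For a chamber $y$, the map $\delta_*(y,\cdot)$ sends each spherical residue of the other half onto a residue of $W$ of the same type. The longest element of the image has exactly one preimage.
\end{enumerate}
For a panel $P$ and a chamber $y$ of the other half, let $P^y$ be $P$ with this distinguished preimage removed. Thickness gives $|P^y|\geq2$.

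\subsection*{Complexes of groups}

Let $\mc Q$ be a poset. Let $(G_R)_{R\in\mc Q}$ be groups with compatible monomorphisms $G_T\to G_R$ for $T\leq R$, written as inclusions. The \emph{local development} at $R$ is the poset
\[ \mc Q(R)=\{(gG_T,T)\mid T\leq R,\ g\in G_R\}\ \sqcup\ \{T\in\mc Q\mid T>R\}. \]
The first part is ordered componentwise and lies below the second. The realization $|\mc Q(R)|$ is a cone with apex $(G_R,R)$. A piecewise Euclidean structure on $|\mc Q|$ pulls back to $|\mc Q(R)|$.

\begin{theorem}[{\cite[Theorem~II.12.28; also III.$\mc C$.4.17]{BH99}}]\label{thm:BH}
Suppose that $|\mc Q|$ is simply connected and piecewise Euclidean, with finitely many isometry types of simplices. If the open star of the apex in each $|\mc Q(R)|$ is locally $\mathrm{CAT}(0)$, then all maps $G_R\to\varinjlim G_T$ are injective.
\end{theorem}

\begin{theorem}[Davis {\cite{Da98}}]\label{thm:Davis}
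The realization of the poset of spherical residues of a building of type $(W,S)$ has a piecewise Euclidean $\mathrm{CAT}(0)$ metric, in which the shape of a simplex depends only on $(W,S)$ and the types of its vertices.
\end{theorem}

\section{Commutator blueprints}\label{sec:blue}

\begin{convention}
As in \cite{BiRGD}, the type of a blueprint has labels in $\{2,3,4,6,\infty\}$, and its edges labelled $6$ are directed. We fix a split Kac--Moody group over $\FF_2$ with this directed diagram and denote its RGD-system by $\mc K$.
\end{convention}

Let $\Min(w)$ be the set of minimal galleries from $1$ to $w$. Consider a family $\mc M$ of sets $M^\Gamma_{\alpha,\beta}\subseteq(\alpha,\beta)$, given for all $w\in W$, $\Gamma\in\Min(w)$ and $\alpha\leq_\Gamma\beta$ in $\Phi(w)$. Let $U_w^{\mc M}$ be the group with generators $u_\alpha$, $\alpha\in\Phi(w)$, and relations
\[ u_\alpha^2=1,\qquad[u_\alpha,u_\beta]=\prod\nolimits_{\gamma\in M^\Gamma_{\alpha,\beta}}u_\gamma\qquad(\Gamma\in\Min(w),\ \alpha\leq_\Gamma\beta), \]
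where the product is taken in the order $\leq_\Gamma$. By (T1), every RGD-system $\mc D$ over $\FF_2$ determines such a family $\mc M_{\mc D}$.

\begin{definition}[\cite{BiRGD,BiUnc}]
The family $\mc M$ is a \emph{commutator blueprint} if it satisfies:
\begin{enumerate}[label=(CB\arabic*)]
\item $M^\Gamma_{\alpha,\beta}$ does not change when $\Gamma$ is prolonged.
\item For $m_{st}<\infty$ and $\Gamma\in\Min(r_{\{s,t\}})$, the sets $M^\Gamma_{\alpha,\beta}$ are those of $\mc M_{\mc K}$. For $m_{st}=6$ this is only required of the gallery singled out by the direction.
\item $|U_w^{\mc M}|=2^{\ell(w)}$ for all $w\in W$.
\end{enumerate}
It is \emph{Weyl-invariant} if $M^{\Gamma'}_{s\alpha,s\beta}=sM^\Gamma_{\alpha,\beta}$ whenever the type of $\Gamma'$ is $s$ followed by the type of $\Gamma$. It is \emph{locally Weyl-invariant} if this holds for linked $\alpha,\beta$. It is \emph{faithful} if all maps $U_w^{\mc M}\to\varinjlim U_{w'}^{\mc M}$ are injective, the limit being taken over $(W,\preceq)$. It is \emph{integrable} if it equals some $\mc M_{\mc D}$.
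\end{definition}

\begin{theorem}[{\cite[Theorem~A]{BiRGD}}]\label{thm:BiRGD}
A commutator blueprint is integrable if and only if it is faithful and Weyl-invariant.
\end{theorem}

We shall repeatedly use \emph{collection}. Let $\Psi$ be closed, and let a group be generated by elements $u_\gamma$, $\gamma\in\Psi$, with $u_\gamma^2=1$ and $[u_\gamma,u_\delta]\in\langle u_\xi\mid\xi\in(\gamma,\delta)\rangle$. The last generator normalizes the subgroup generated by the others. By induction, every element is an ordered product of distinct generators, and the order of the group is at most $2^{|\Psi|}$. With (CB3), this shows that $U_w^{\mc M}\to U_{w'}^{\mc M}$ is injective for $w\preceq w'$.

\begin{lemma}\label{lem:local}
Let $\mc M$ be a locally Weyl-invariant commutator blueprint. Let $J$ be spherical and let $w$ be the shortest element of $wW_J$. Then there is an epimorphism $\pi:U^{\mc M}_{wr_J}\to U^{\mc K}_{r_J}$ with $\pi^{-1}(U_v^{\mc K})=U_{wv}^{\mc M}$ for all $v\in W_J$.
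\end{lemma}
\begin{proof}
We have $\Phi(wv)=\Phi(w)\sqcup w\Phi(v)$ for $v\in W_J$. Let $\alpha\in\Phi(w)$ and $\beta\in\Phi(wr_J)$. Lemma~\ref{lem:interval}, applied to $wW_J$ and $\{-\alpha,-\beta\}$, gives $(\alpha,\beta)\subseteq\Phi(w)$. Hence $U_w^{\mc M}$ is normal in $U^{\mc M}_{wr_J}$.

Now let $\alpha\neq\beta\in\Phi_J^+$. By (R1) for $W_J$, both roots cut a rank $2$ residue $pW_I\subseteq W_J$. Take $p$ shortest in it, and let $\Gamma_0\in\Min(r_I)$ be a gallery to which (CB2) applies. Since $p\preceq pr_I\preceq r_J$, some $\Gamma_1\in\Min(r_J)$ contains the translate of $\Gamma_0$ by $p$. We may assume $\alpha\leq_{\Gamma_1}\beta$. Let $\Gamma_2\in\Min(wr_J)$ end with the translate of $\Gamma_1$ by $w$. Truncate $\Gamma_2$ at $wpr_I$ using (CB1), and remove its first $\ell(wp)$ steps using local Weyl-invariance. This gives
\[ M^{\Gamma_2}_{w\alpha,w\beta}=wp\,M^{\Gamma_0}_{p^{-1}\alpha,p^{-1}\beta}. \]
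The same computation applies to $\mc M_{\mc K}$ and $\Gamma_1$. By (CB2), the commutation relation of $\alpha,\beta$ along $\Gamma_1$ in $U^{\mc K}_{r_J}$ is therefore preserved by the assignment $u_\gamma\mapsto u_{w\gamma}\in U^{\mc M}_{wr_J}$.

By collection, one such relation for each pair, together with the relations $u_\gamma^2=1$, presents $U^{\mc K}_{r_J}$. We obtain an epimorphism $U^{\mc K}_{r_J}\to U^{\mc M}_{wr_J}/U^{\mc M}_w$ which maps $U_v^{\mc K}$ onto $U_{wv}^{\mc M}/U_w^{\mc M}$. It is bijective by (CB3), and its inverse defines $\pi$.
\end{proof}

\section{Main result}\label{sec:main}

The next theorem places no restriction on the root groups.

\begin{theorem}\label{thm:dev}
Let $\mc D$ be an RGD-system of type $(W,S)$, with subgroups $U_w$. Let $(V_w)_{w\in W}$ be groups with compatible inclusions $V_w\leq V_{w'}$ for $w\preceq w'$. Suppose that for each spherical $J$ and each $w$ shortest in $wW_J$, there is an epimorphism $\pi:V_{wr_J}\to U_{r_J}$ with $\pi^{-1}(U_v)=V_{wv}$ for all $v\in W_J$. Then all maps $V_w\to\varinjlim V_{w'}$ are injective.
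\end{theorem}
\begin{proof}
Let $\mc Q$ be the poset of spherical residues of $W$. We give $|\mc Q|$ the metric of Theorem~\ref{thm:Davis}. It is contractible and has finitely many shapes. For $R\in\mc Q$ let $\hat R$ be the longest element of $R$, and put $G_R=V_{\hat R}$. If $T\subseteq R$, then $\hat T\preceq\hat R$, so we have compatible inclusions $G_T\leq G_R$.

Fix $R=wW_J$ with $w$ shortest, and let $\pi$ be as in the hypothesis. Let $R_-$ be the $J$-residue of $c_-$ in $\Delta_-$. For a residue $T=wvW_I\subseteq R$, let $T_-\subseteq R_-$ be the $I$-residue of $vc_-$.

By (T3), the stabilizer of $T_-$ in $U_+$ is the stabilizer of the chamber $w^{-1}\hat Tc_-$. By (T2) it equals $U_{w^{-1}\hat T}$, whose preimage under $\pi$ is $G_T$. In particular, the stabilizer of $R_-$ in $U_+$ is $U_{r_J}$. By (T2), every residue inside $R_-$ is a $U_+$-translate of exactly one $T_-$. The translating element stabilizes $R_-$, so it lies in $U_{r_J}$. It follows that
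\[ (gG_T,T)\longmapsto\pi(g)T_- \]
is a type-preserving isomorphism from the first part of $\mc Q(R)$ onto the poset of residues contained in $R_-$.

The spherical residues properly containing $R$, and those properly containing $R_-$, both correspond to the spherical sets $J'\supsetneq J$. So $|\mc Q(R)|$ is isomorphic to the star of the vertex $R_-$ in the Davis realization of $\Delta_-$. The isomorphism preserves types, and hence the shapes of simplices. By Theorem~\ref{thm:Davis}, the open star is locally $\mathrm{CAT}(0)$.

By Theorem~\ref{thm:BH}, each $V_w=G_{\{w\}}$ embeds in $\varinjlim G_R$. These embeddings are compatible with the inclusions $V_w\leq V_{ws}$ for $w\preceq ws$, because $G_{\{w,ws\}}=V_{ws}$. They therefore factor through $\varinjlim V_{w'}$.
\end{proof}

\begin{corollary}\label{cor:faithful}
Every locally Weyl-invariant commutator blueprint is faithful. A commutator blueprint is integrable if and only if it is Weyl-invariant.
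\end{corollary}
\begin{proof}
By Lemma~\ref{lem:local}, Theorem~\ref{thm:dev} applies with $\mc D=\mc K$ and $V_w=U_w^{\mc M}$. The second statement now follows from Theorem~\ref{thm:BiRGD}.
\end{proof}

\section{Exposed sets of roots}\label{sec:exp}

In this section $(W,S)$ is any Coxeter system of finite rank.

\begin{definition}\label{def:exposed}
A finite non-empty set $\Theta\subseteq\Phi_+$ is \emph{exposed} if for every $N\in\NN$ there is a negative root $\eta$ such that:
\begin{enumerate}[label=(E\arabic*)]
\item $\eta\subsetneq\omega$ and $d(\eta,\omega)\geq N$ for all $\omega\in\Theta$;
\item each positive root in $L(\Theta)$ either properly contains $\eta$, or is orthogonal to all roots in $\Theta\cup\{\eta\}$.
\end{enumerate}
\end{definition}

Non-empty subsets of exposed sets are exposed. We first reduce exposedness to finding a single root in a small parabolic subgroup.

\begin{lemma}\label{lem:quadrant}
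Let $\eta\subsetneq\omega$. If $\gamma$ is linked to $\omega$ but not to $\eta$, and $\gamma\cap\eta\neq\emptyset$, then $\eta\subsetneq\gamma$.
\end{lemma}
\begin{proof}
We have $\gamma\neq-\omega$, and we may assume $\gamma\neq\omega$. By (R1), both $\gamma$ and $-\gamma$ meet $-\omega\subseteq-\eta$. So the empty one among the sets $(\pm\gamma)\cap(\pm\eta)$ is $(-\gamma)\cap\eta$.
\end{proof}

\begin{lemma}\label{lem:reduce}
Let $K\subseteq S$ be a set whose proper subsets are all spherical, and let $\Theta\subseteq\Phi_K^+$ be finite and non-empty. Suppose that some negative root $\eta_0\in\Phi_K$ is properly contained in every root of $\Phi_K^+\cap L(\Theta)$. Then $\Theta$ is exposed.
\end{lemma}
\begin{proof}
Let $\varepsilon$ be as in (R2), and expand roots in the basis of simple roots. If $\gamma\in\Phi_+\setminus\{\alpha_p\}$ and $(\gamma|\alpha_p)>0$, then $p\gamma$ is positive and its coefficient sum is smaller by at least $2\varepsilon$. Every non-simple positive root admits such a step. Hence bounded sets of roots are finite.

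Let $F$ be the set of $\alpha=\sum_{p\in K}\lambda_p\alpha_p\in\Phi_K$ such that $|\lambda_p|<1/\varepsilon$ for some $p\in K$. The form is positive definite on the span of the $\alpha_q$ with $q\in K\setminus\{p\}$, and $(\alpha|\alpha)=1$. So $F$ is bounded, and therefore finite.

\emph{Claim: If $\gamma\in\Phi_+\setminus\Phi_K$ is not orthogonal to $\Phi_K$, then some $v\in W_K$ maps all roots of $\Phi_K$ linked to $\gamma$ into $F$.}

Performing the steps above with $p\in K$ for as long as possible, we find $v\in W_K$ with $(v\gamma|\alpha_p)\leq0$ for all $p\in K$. One of these numbers is at most $-\varepsilon$. The coefficients of a root all have the same sign. So $|(v\gamma|v\alpha)|<1$ forces $v\alpha\in F$ for $\alpha\in\Phi_K$, which proves the claim.

Fix $\omega_0\in\Theta$ and put $g=r_{\eta_0}r_{\omega_0}$. Then $g\eta_0\subsetneq g\omega_0\subsetneq\eta_0$. So the roots $\eta_n=g^n\eta_0\in\Phi_K$ decrease strictly, and $d(\eta_n,\omega)\geq n$ for all $\omega\in\Theta$. Take $n\geq N$ larger than all values of $d$ on nested pairs in $F$, and put $\eta=\eta_n$. Then (E1) holds.

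Let $\gamma\in\Phi_+$ be linked to $\omega\in\Theta$. If $\gamma\in\Phi_K$, or if $\gamma$ is orthogonal to $\Phi_K$, then (E2) holds for $\gamma$. Otherwise the claim shows that $\gamma$ is not linked to $\eta$. Since $W_K\subseteq\gamma$, Lemma~\ref{lem:quadrant} gives $\eta\subsetneq\gamma$.
\end{proof}

For $J=\{s,t\}$ with $m=m_{st}<\infty$, number $\Phi_J^+$ as $\beta_1=\alpha_s$, $\beta_2=s\alpha_t$, $\beta_3=st\alpha_s,\dots,\beta_m=\alpha_t$.

\begin{proposition}\label{prop:exposed}
The set $\Theta$ is exposed in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $m_{st}=\infty$ and $\Theta=\{\alpha_s\}$.
\item $\{r,s,t\}$ is a heavy triangle with $m_{rs},m_{st}\geq4$, and $\Theta=\{\beta_2,\dots,\beta_{m-1}\}$.
\item $\{r,s,t\}$ is a heavy triangle with $m_{st}=6$, and $\Theta=\{\beta_3,\beta_4,\beta_5\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
In case (a), apply Lemma~\ref{lem:reduce} with $K=\{s,t\}$ and $\eta_0=-\alpha_t$.

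In the other cases put $K=\{r,s,t\}$ and $c=rst$. No braid move or cancellation applies to the word $rstrst\cdots$. So it is the type of an infinite minimal gallery $\Gamma$ starting at $1$. Let $\gamma_1,\gamma_2,\dots$ be the positive roots whose walls it crosses. Then $\gamma_{i+3}=c\gamma_i$.

\emph{Claim 1: No $\gamma_i$ lies in $L(\Theta)$.}

Put $k_{pq}=2\cos(\pi/m_{pq})\geq1$ for $p\neq q\in K$. Let $\omega=\lambda\alpha_s+\mu\alpha_t\in\Theta$; then $\lambda,\mu\geq1$. The numbers $y_i=-(\omega|\gamma_i)$ satisfy
\begin{align*}
y_1&=\tfrac12(k_{rs}\lambda+k_{rt}\mu),\\
y_2&=\tfrac12(k_{rs}^2-2)\lambda+\tfrac12(k_{st}+k_{rs}k_{rt})\mu,\\
y_3&=-(\omega|\alpha_t)+k_{rt}y_1+k_{st}y_2.
\end{align*}
Clearly $y_1\geq1$. In case (b) we have $k_{rs}^2\geq2$, so $y_2\geq1$. In case (c) we have $\lambda\leq2$ and $\mu\geq\sqrt3$, so $y_2\geq-1+\frac12(3+\sqrt3)>1$. As $(\omega|\alpha_t)\leq1$, we get $y_3\geq y_1$ in both cases.

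Next, $\gamma_4=-\gamma_1+k_{rs}\gamma_2+k_{rt}\gamma_3$. In the same way $y_{i+3}=-y_i+ky_{i+1}+k'y_{i+2}$ with $k,k'\geq1$ for all $i$. So the inequalities $y_i\geq1$, $y_{i+1}\geq1$ and $y_{i+2}\geq y_i$ pass from $i$ to $i+1$. Hence $y_i\geq1$ for all $i$, and Claim 1 follows from (R1).

\emph{Claim 2: For large $n$, no root of $\Phi_K\cap L(\Theta)$ is linked to $\gamma_{6n+1}$.}

The group $W_K$ is a cocompact triangle group of the hyperbolic plane. Its walls form a locally finite family of lines, and two roots are linked exactly when their lines meet. The element $c$ reverses orientation and has infinite order. So it is a glide reflection, with an axis $A$, an attracting endpoint $\xi_+$ and a repelling endpoint $\xi_-$.

Since $c$ exchanges the two sides of $A$, the axis is not a wall: otherwise $\Gamma$ would cross that wall infinitely often. By local finiteness, no sequence of walls converges to $A$. In particular no wall ends at $\xi_\pm$, because its translates under suitable powers of $c$ would converge to $A$.

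Consequently, for $\omega\in\Theta$, the line of $c^{-n}\omega$ shrinks to $\xi_-$ and the line of $c^n\gamma_1$ shrinks to $\xi_+$. If some wall met both lines for infinitely many $n$, these walls would converge to $A$, which is impossible. Translating by $c^n$ gives Claim 2.

Put $\eta_0=-\gamma_{6n+1}$ with $n$ large. By Claim 1, each $\gamma\in\Phi_K^+\cap L(\Theta)$ contains all of $\Gamma$, so $\gamma\cap\eta_0\neq\emptyset$. Claim 1 also shows that $\eta_0$ does not cut $W_J$, so $W_J\subseteq-\eta_0$. For $\omega\in\Theta$, both $\omega$ and $-\omega$ therefore meet $-\eta_0$, and (R1) gives $\eta_0\subsetneq\omega$. By Claim 2 and Lemma~\ref{lem:quadrant}, the hypothesis of Lemma~\ref{lem:reduce} is satisfied.
\end{proof}

\begin{notation}\label{not:heavy}
Consider an RGD-system over $\FF_2$ whose type has a heavy triangle. Such a triangle has a label $6$ or two labels $4$. Put $u_i=u_{\beta_i}$. By the list of rank $2$ relations in \cite[Section~2]{BiRGD}, we can name its vertices $r,s,t$, with $J=\{s,t\}$, so that one of the following holds.
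\begin{enumerate}[label=(\roman*)]
\item $m_{st}=m_{rs}=4$, and the only non-trivial commutator $[u_i,u_j]$ with $i<j$ is $[u_1,u_4]=u_2u_3$. We put $\Omega=Z=\{\beta_2,\beta_3\}$.
\item $m_{st}=6$, and the non-trivial commutators are $[u_1,u_3]=u_2$, $[u_1,u_5]=u_2u_4$, $[u_1,u_6]=u_2u_3u_4u_5$ and $[u_2,u_6]=[u_3,u_5]=u_4$. We put $\Omega=\{\beta_3,\beta_5\}$ and $Z=\{\beta_4\}$.
\end{enumerate}
In both cases there is a homomorphism $\chi:U_{r_J}\to\ZZ/2$ with $\chi(u_\beta)=1$ exactly for $\beta\in\Omega$. The elements $u_\zeta$ with $\zeta\in Z$ are central in $U_{r_J}$, and their product is a commutator. The set $\Theta=\Omega\cup Z$ is exposed by Proposition~\ref{prop:exposed}.
\end{notation}

\section{Examples of RGD-systems}\label{sec:ex}

In this section all labels lie in $\{3,4,6\}$ and there is a heavy triangle. We work inside the Kac--Moody system $\mc K$ and use Notation~\ref{not:heavy}. We shall make the commutator of two distant root elements equal to a central element of a rank $2$ residue between them. This shape of relation follows Bischof's examples of type $(4,4,4)$ in \cite{BiCon}.

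We need four facts.
\begin{enumerate}[label=(K\arabic*)]
\item The maps $u_\gamma\mapsto u_{w\gamma}$ for $w\in W$, and $u_\gamma\mapsto u_{-\gamma}$, are induced by automorphisms. The latter is the Chevalley involution.
\item If $\gamma\subsetneq\delta$, then $[u_\gamma,u_\delta]=1$. Indeed, by \cite[Theorem~C]{Bi22} nested root groups commute in every $2$-spherical RGD-system with complete diagram and without rank $2$ groups $B_2(2)$, $G_2(2)$, $G_2(3)$, ${}^2F_4(2)$. As in \cite{BiTree}, apply this over $\FF_4$ and restrict to $\FF_2$.
\item No root is orthogonal to all of $\Theta$. Otherwise $W$ would have a finite reflection subgroup of rank $3$, and hence a finite parabolic subgroup of rank at least $3$.
\item If $w\Phi_J^+=\Phi_J^+$, then $w=1$. Indeed, two distinct spherical rank $2$ residues can be stabilized by the same reflections only if there is a spherical residue of rank $3$ \cite[Proposition~2.7]{CM06}. So $w\in W_J$, and then $w=1$.
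\end{enumerate}

Choose roots $\eta_n$, $n\in\NN$, as in Definition~\ref{def:exposed} for $\Theta$. Put
\[ v_n=r_{\eta_n},\qquad A_n=-v_n\Omega,\qquad A_n'=r_Jv_n\Omega. \]
By (K3), every positive root in $L(\Theta)$ properly contains $\eta_n$. Hence
\begin{equation}\label{eq:chain}
\alpha\subsetneq\eta_n\subsetneq\beta\subsetneq-r_J\eta_n\subsetneq\alpha'\qquad(\alpha\in A_n,\ \beta\in\Phi_J^+,\ \alpha'\in A_n').
\end{equation}
By (E1) we can choose the $\eta_n$ so that the finite sets $D_n=\{d(\alpha,\alpha')\mid\alpha\in A_n,\ \alpha'\in A'_n\}$ are pairwise disjoint.

A \emph{pattern} is a pair $\tau=(w,n)\in W\times\NN$. Put $A_\tau=wA_n$, $A'_\tau=wA'_n$ and $z_\tau=\prod_{\zeta\in Z}u_{w\zeta}$. We call $\tau$ \emph{visible} in a closed set $\Psi$ if $\Psi$ meets both $A_\tau$ and $A'_\tau$. In that case $w\Phi_J^+\subseteq\Psi$ by \eqref{eq:chain}. By (K4) and the choice of the $D_n$, only finitely many patterns are visible in $\Psi$.

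\begin{lemma}\label{lem:pattern}
Let $\tau=(w,n)$ be visible in the closed set $\Psi$.
\begin{enumerate}[label=(\alph*)]
\item We have $\Psi\cap L(w\Theta)=w\Phi_J^+$.
\item The elements $u_{w\zeta}$ with $\zeta\in Z$ are central in $U_\Psi$, and $z_\tau\in[U_\Psi,U_\Psi]$.
\item There are homomorphisms $\varphi_\tau,\psi_\tau:U_\Psi\to\ZZ/2$ whose values on the generators $u_\gamma$ are given by the indicator functions of $A_\tau$ and $A'_\tau$, respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
By (K1) we may assume $w=1$. Let $\Psi\subseteq\Phi(a,b)$. Visibility and \eqref{eq:chain} give $a\in\eta_n$ and $r_Jb\in\eta_n$. They also give $b\notin\eta_n$ and $r_Ja\notin\eta_n$. Observe that a root in $L(\Theta)$ which contains a chamber of $\eta_n$ is positive, since otherwise its opposite would contain $\eta_n$.

(a) Let $\gamma\in\Psi\cap L(\Theta)$. The observation applies to $\gamma\ni a$ and to $-r_J\gamma\ni r_Jb$. So $1\in\gamma$ and $r_J\notin\gamma$, which means $\gamma\in\Phi_J^+$.

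(b) Let $\zeta\in Z$. By (a) and (R1), each $\gamma\in\Psi$ lies in $\Phi_J^+$ or is nested with $\zeta$. Now use Notation~\ref{not:heavy} and (K2).

(c) Let $\Psi'$ be $-v_n\Psi$ or $v_nr_J\Psi$. By (K1) it suffices to show that the indicator function of $\Omega$ defines a homomorphism on $U_{\Psi'}$. By collection, we only have to check the commutation relations. All roots of $\Psi'$ contain the chamber $v_nb$, respectively $v_nr_Ja$, which lies in $\eta_n$.

Suppose that some $u_\omega$ with $\omega\in\Omega$ occurs in $[u_\gamma,u_\delta]$, where $\gamma,\delta\in\Psi'$. By (K2) the roots $\gamma$ and $\delta$ are linked, so both are linked to $\omega$ by (R1). They are positive by the observation, and Lemma~\ref{lem:interval} puts them in $\Phi_J^+$. So this is a relation of $U_{r_J}$, and it is respected because $\chi$ is a homomorphism.
\end{proof}

Fix $I\subseteq\NN$. For closed $\Psi$ and $x,y\in U_\Psi$ define
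\[ x*y=xy\,\kappa(x,y),\qquad\kappa(x,y)=\prod\nolimits_\tau z_\tau^{\varphi_\tau(x)\psi_\tau(y)}, \]
where $\tau$ runs over the patterns in $W\times I$ that are visible in $\Psi$.

\begin{proposition}\label{prop:twist}
The operation $*$ is a group law, and the commutators $[u_\alpha,u_\beta]_*$ define a Weyl-invariant commutator blueprint $\mc M_I$. For $\alpha\in A_n$ and $\alpha'\in A_n'$, we have $[u_\alpha,u_{\alpha'}]_*\neq1$ if and only if $n\in I$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:pattern}, $\kappa$ is bimultiplicative. Its values are central, have order at most $2$, and lie in $[U_\Psi,U_\Psi]$. It is trivial whenever one argument lies in $[U_\Psi,U_\Psi]$. So both bracketings of $x*y*y'$ equal $xyy'\kappa(x,y)\kappa(x,y')\kappa(y,y')$. The identity is $1$, and $x^{-1}\kappa(x,x)$ is inverse to $x$. Moreover,
\begin{equation}\label{eq:comm}
[x,y]_*=[x,y]\,\kappa(x,y)\,\kappa(y,x).
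\end{equation}
Since $A_\tau\cap A'_\tau=\emptyset$, we have $u_\gamma*u_\gamma=1$.

If $\Psi'\subseteq\Psi$ is closed, then patterns not visible in $\Psi'$ contribute nothing on $U_{\Psi'}$. So $(U_{\Psi'},*)$ is a subgroup of $(U_\Psi,*)$. Removing the last root of $\Psi$ gives a subgroup of index $2$ which does not contain the last generator. By induction, each element of $U_\Psi$ is a unique ordered $*$-product of distinct generators.

By \eqref{eq:chain} and \eqref{eq:comm}, we have $[u_\alpha,u_\beta]_*\in U_{(\alpha,\beta)}$. Let $M^\Gamma_{\alpha,\beta}\subseteq(\alpha,\beta)$ index its expression as a $\leq_\Gamma$-ordered $*$-product. Axiom (CB1) follows from the compatibility with closed subsets. Axiom (CB2) holds because, by \eqref{eq:chain}, no pattern is visible in a set of pairwise linked roots. The group $U_w^{\mc M_I}$ maps onto $(U_{\Phi(w)},*)$, so (CB3) follows by collection. The group $W$ permutes the patterns in $W\times I$, so (K1) gives Weyl-invariance.

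For the last assertion take $\Psi=[\alpha,\alpha']$. By (K2), \eqref{eq:chain} and \eqref{eq:comm}, $[u_\alpha,u_{\alpha'}]_*$ is the product of the $z_\tau$ over all $\tau=(w,k)\in W\times I$ with $\alpha\in A_\tau$ and $\alpha'\in A'_\tau$. Disjointness of the sets $D_k$ forces $k=n$. So the product is empty if $n\notin I$.

If $n\in I$, the pattern $(1,n)$ occurs. Suppose that $(w,n)$ occurs and $wZ\cap Z\neq\emptyset$. Then $w\Phi_J^+\subseteq\Psi\cap L(\Theta)=\Phi_J^+$, so $w=1$ by (K4). The commutator is thus a product of central root elements in which each $u_\zeta$ with $\zeta\in Z$ occurs exactly once. It is non-trivial by (T1).
\end{proof}

\begin{theorem}\label{thm:many}
There are $2^{\aleph_0}$ isomorphism classes of finitely generated groups admitting an RGD-system of type $(W,S)$ over $\FF_2$.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:faithful}, $\mc M_I$ comes from an RGD-system. Let $G_I$ be the subgroup generated by its root groups; it inherits the RGD-system. The element $u_{-\alpha_s}u_{\alpha_s}u_{-\alpha_s}$ conjugates $u_\gamma$ to $u_{s\gamma}$. So each $u_\gamma$ is a word in the $u_{\pm\alpha_s}$, and this word does not depend on $I$.

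By Proposition~\ref{prop:twist} and Weyl-invariance, the root groups of $\alpha\in A_n$ and $\alpha'\in A_n'$ commute in $G_I$ exactly when $n\notin I$. The epimorphisms from the free group on the symbols $u_{\pm\alpha_s}$ onto the groups $G_I$ therefore have pairwise distinct kernels. A countable group receives only countably many homomorphisms from this free group. So each isomorphism class occurs for only countably many $I\subseteq\NN$.
\end{proof}

\section{Finiteness properties}\label{sec:fin}

In this section $\mc D$ is an RGD-system of any type with finite root groups. We filter $\Delta_+\times\Delta_-$ by codistance, in the manner of \cite{Ab96}. We then construct two functions, one on each half, which jump only at large codistance from each other.

\subsection*{Pairs of chambers}

Let $X$ be the graph on $\Delta_+\times\Delta_-$ in which an edge replaces one coordinate by an adjacent chamber. A \emph{triangle} consists of three vertices in $P\times\{y\}$ or $\{x\}\times P$, where $P$ is a panel. A \emph{square} is a set $\{x,x'\}\times\{y,y'\}$ with $x,x'$ adjacent and $y,y'$ adjacent. The \emph{height} $h(x,y)=\ell(\delta_*(x,y))$ changes by at most $1$ along an edge. Let $X_k$ be the subgraph induced on the vertices of height at most $k$, and $X_\infty=X$.

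A \emph{cochain} is an antisymmetric integer function $\sigma$ on oriented edges. A \emph{potential} for $\sigma$ on a subgraph is a function $p$ on its vertices with $\sigma(e,e')=p(e')-p(e)$ for each of its edges $(e,e')$.

\begin{lemma}\label{lem:potential}
Let $k\leq\infty$. Suppose that a cochain $\sigma$ sums to zero around all triangles, and around all squares having a vertex of height less than $k$. Then every potential on $X_0$ extends to $X_k$.
\end{lemma}
\begin{proof}
Let $p$ be a potential on $X_{j-1}$, where $1\leq j\leq k$ is finite. Let $e=(x,y)$ have height $j$, and put $w=\delta_*(x,y)$. The neighbours of $e$ of height $j-1$ arise by moving $x$ in its $s$-panel, where $\ell(sw)<\ell(w)$, or by moving $y$ in its $t$-panel, where $\ell(wt)<\ell(w)$. Both kinds exist. Each such neighbour $e'$ proposes the value $p(e')+\sigma(e',e)$ for $p(e)$.

By the condition on triangles, neighbours obtained from the same panel propose the same value. Given $s$ and $t$ as above, pick $x'\neq x$ in the $s$-panel of $x$. Let $Q$ be the $t$-panel of $y$, and pick $y'\in Q^{x'}\setminus\{y\}$. Then $h(x',y')\leq h(x',y)=j-1$. The square $\{x,x'\}\times\{y,y'\}$ shows that $(x',y)$ and $(x,y')$ propose the same value. So all proposals agree, and they define $p(e)$.

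It remains to check an edge between vertices of height $j$, say $(x,y)$ and $(x,y')$. Both have the same codistance $w$. Choose $s$ with $\ell(sw)<\ell(w)$, and $x'\neq x$ in the $s$-panel of $x$. Then $(x',y)$ and $(x',y')$ have height $j-1$, and the resulting square gives the required identity.
\end{proof}

Taking $\sigma=0$ and $k=\infty$, we recover the known fact that $X_0$ is connected.

\begin{lemma}\label{lem:FP2}
If $G$ is of type $\FP_2$, then $H_1(X_0,\ZZ)$ is generated by closed paths of bounded length.
\end{lemma}
\begin{proof}
The root groups generate a normal subgroup $G^\dagger$, and $G=HG^\dagger$. The group $H\cap G^\dagger$ is generated by the finitely many elements $m(u)^{-1}m(u')$ with $u,u'\in U_{\alpha_s}\setminus\{1\}$ and $s\in S$ \cite[Corollary~8.79 and the following remark]{AB08}. Since $G$ is finitely generated, so is $H$.

By (T2), the module of $0$-chains of $X_0$ is $\ZZ[G/H]$. As $X_0$ is connected, its module of $0$-boundaries is $I_G/\ZZ G\,I_H$, where $I_G$ and $I_H$ are the augmentation ideals. This module is finitely presented, because $I_G$ is finitely presented and $H$ is finitely generated. The module of $1$-chains is finitely generated, since $X_0$ is locally finite. So the kernel $H_1(X_0,\ZZ)$ of the boundary map is a finitely generated $\ZZ G$-module.
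\end{proof}

\subsection*{Cuts}

Let $x_0$ and $y_0$ be chambers in different halves. For $x$ in the half of $x_0$ and $y$ in the half of $y_0$, define the \emph{positions}
\[ a(x)=\delta_*(x_0,y_0)\,\delta_*(y_0,x),\qquad b(y)=\delta_*(x_0,y). \]
Then $\delta_*(x,y)=a(x)^{-1}b(y)$ whenever $x=x_0$ or $y=y_0$. Let $A=-A$ and $B=-B$ be sets of roots. Call $x$ \emph{$A$-accessible} if there is a gallery from $x_0$ to $x$ such that $a$ maps the panel of each step to a panel in the wall of a root of $A$. Define $B$-accessibility of $y$ in the same way, using $y_0$ and $b$.

\begin{lemma}\label{lem:product}
Put $W_0=\langle r_\gamma\mid\gamma\in A\cap B\rangle$ and assume $W_0B=B$. If $x$ is $A$-accessible and $y$ is $B$-accessible, then $\delta_*(x,y)\in a(x)^{-1}W_0\,b(y)$.
\end{lemma}
\begin{proof}
We use induction along the two galleries. Let $x,x'$ be consecutive in the first, with $s$-panel $P$. Let $y,y'$ be consecutive in the second, with $t$-panel $Q$. Assume the assertion for $(x,y)$, $(x',y)$ and $(x,y')$. Write $w=\delta_*(x,y)=a(x)^{-1}zb(y)$ with $z\in W_0$.

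Suppose $sw\neq wt$. Then $\langle s\rangle w\langle t\rangle$ has four elements, and its longest element $\hat w$ satisfies $\ell(s\hat wt)=\ell(\hat w)-2$. Choose $(p,q)\in P\times Q$ at codistance $\hat w$, and let $\delta$ denote Weyl distance. The twin building axioms give $\delta_*(p',q')=\delta(p',p)\,\hat w\,\delta(q,q')$ on $P\times Q$. Consequently
\[ \delta_*(x',y')=\delta_*(x',y)\,w^{-1}\,\delta_*(x,y')\in a(x')^{-1}W_0\,b(y'). \]

Suppose $sw=wt$. Then $a(x)sa(x)^{-1}=zb(y)tb(y)^{-1}z^{-1}$ is the reflection of a root in $A\cap zB=A\cap B$. So this reflection and $b(y)tb(y)^{-1}$ lie in $W_0$. It follows that $W_0a(x')=W_0a(x)$ and $W_0b(y')=W_0b(y)$, and that $\delta_*(x',y')\in\{w,sw\}\subseteq a(x)^{-1}W_0\,b(y)$.
\end{proof}

For an integer function $f$ on one half, let $\partial f$ be the set of panels on which $f$ is not constant.

\begin{definition}
Let $\Omega\subseteq\Phi$. An \emph{$\Omega$-cut at $(x_0,y_0)$} is a non-constant integer function $f$ on the half of $x_0$ such that every $P\in\partial f$ satisfies:
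\begin{enumerate}[label=(C\arabic*)]
\item $a(P)$ lies in the wall of a root of $\Omega$;
\item $f$ is not constant on $P^{y_0}$;
\item the chambers of $P$ are $L(\Omega)$-accessible.
\end{enumerate}
\end{definition}

\begin{convention}\label{conv:V}
Until the end of the proof of Theorem~\ref{thm:notFP2}, let $J=\{s\}$, or let $J=\{s,t\}$ with $m_{st}$ finite and even. Let $V$ be a proper subgroup of $U_{r_J}$, and put $\Omega=\{\omega\in\Phi_J^+\mid U_\omega\not\leq V\}$. This set is non-empty.
\end{convention}

\begin{lemma}\label{lem:cut}
If $v=\delta_*(x_0,y_0)$ lies in every positive root of $L(\Omega)$, then there is an $\Omega$-cut at $(x_0,y_0)$.
\end{lemma}
\begin{proof}
Assume first that $v=1$. Conjugation by a representative of $r_J$ takes $U_\beta$ to $U_{-\beta}$ for all $\beta\in\Phi_J$. So Convention~\ref{conv:V} is symmetric in the two signs, and by (T2) we may assume $(x_0,y_0)=(c_-,c_+)$.

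By (T1) and Lemma~\ref{lem:interval}, killing the groups $U_\gamma$ with $\gamma\notin\Phi_J$ defines a retraction $U_+\to U_{r_J}$. Let $\tilde V$ be the preimage of $V$. For $\gamma\in\Phi_+$, we have $U_\gamma\leq\tilde V$ exactly when $\gamma\notin\Omega$. Put
\[ C=\bigcap\nolimits_{\omega\in\Omega}\omega,\qquad E=\{uwc_-\mid u\in\tilde V,\ w\in C\}. \]
For $w\in C$ we have $U_w\leq\tilde V$. So for $u\in U_+$ and $w\in C$, the chamber $uwc_-$ lies in $E$ if and only if $u\in\tilde V$.

Let $P$ be the $p$-panel of such a chamber $uwc_-\in E$, where $p\in S$. Let $\gamma$ be the positive root whose wall contains $\{w,wp\}$. If $\gamma\notin\Omega$, then $wp\in C$ and $U_\gamma\leq\tilde V$, so $P\subseteq E$ by (T2). If $\gamma\in\Omega$, then $\gamma=w\alpha_p$, and $P^{c_+}=uU_\gamma wc_-$ meets both $E$ and its complement. So the indicator function $F$ of $E$ satisfies (C1) and (C2).

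We have $c_-\in E$ and $r_Jc_-\notin E$. Hence the $J$-residue of $c_-$ contains a panel $P_0\in\partial F$. Consider the equivalence relation on $\partial F$ generated by lying in a common spherical residue of rank $2$, and let $\mc P$ be the class of $P_0$. To a step $(x,x')$ in a panel of $\mc P$ assign the number $F(x')-F(x)$, and to all other steps assign $0$.

On each panel and on each spherical rank $2$ residue, this assignment is either zero or the difference function of $F$. Every closed gallery in a building can be contracted by moves inside such residues \cite[Theorem~4.3]{Ro89}; here we use that the remaining rank $2$ residues are trees. So the assignment is the difference function of some $f:\Delta_-\to\ZZ$. We have $\partial f=\mc P$, and $f$ inherits (C1) and (C2).

If a spherical residue contains a panel of $\partial F$, then by (T3) all its panels are mapped into walls of roots in $L(\Omega)$. This gives (C3), first for $P_0$ and then for all of $\mc P$.

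Now let $v$ be arbitrary. Take a twin apartment containing $x_0$ and $y_0$, and let $y_1$ be its chamber opposite $x_0$. Let $f$ be an $\Omega$-cut at $(x_0,y_1)$, and let $a_1$ be the position map of that pair. The map $b$ sends a minimal gallery from $y_1$ to $y_0$ to a minimal gallery from $1$ to $v$. So $y_0$ is accessible for $B=\pm\Phi(v)$, and this set is disjoint from $L(\Omega)$ by hypothesis.

Lemma~\ref{lem:product}, applied at $(x_0,y_1)$ with $W_0=1$, gives $\delta_*(x,y_0)=a_1(x)^{-1}v$ for all $L(\Omega)$-accessible $x$. That is, $a(x)=a_1(x)$ for these chambers. Conditions (C1)--(C3) involve only the positions of such chambers. So $f$ is also an $\Omega$-cut at $(x_0,y_0)$.
\end{proof}

\subsection*{Finite presentability}

\begin{theorem}\label{thm:notFP2}
If the set $\Omega$ of Convention~\ref{conv:V} is exposed, then $G$ is not of type $\FP_2$ and $U_+$ is not finitely generated.
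\end{theorem}
\begin{proof}
Let $N\geq1$. Choose $\eta$ as in Definition~\ref{def:exposed}, with $d(\eta,\omega)\geq N+1+\ell(r_J)$ for all $\omega\in\Omega$. Put $v=r_\eta$. Then $v\in\eta$, and $-v\omega\subseteq\eta$ for all $\omega\in\Omega$. By (E2), each positive root in $L(\Omega)$ contains $\eta$ or is fixed by $v$. In both cases it contains $v$.

\emph{Claim 1: Every $\gamma\in L(\Omega)\cap L(v\Omega)$ is orthogonal to all roots in $\Omega\cup v\Omega$.}

Suppose $(\gamma|\eta)\neq0$. By (E2), one of $\pm\gamma$ properly contains $\eta$. The same holds for one of $\pm v\gamma\in L(\Omega)$, so one of $\pm\gamma$ properly contains $-\eta$. These two statements are incompatible. Hence $(\gamma|\eta)=0$, so $v\gamma=\gamma$, and neither of $\pm\gamma$ contains $\eta$. Now (E2) gives Claim 1.

Put $(x_0,y_0)=(c_+,vc_-)$, with position maps $a$ and $b$. Since $v=v^{-1}$, Lemma~\ref{lem:cut} provides an $\Omega$-cut $f_+$ at $(x_0,y_0)$ and an $\Omega$-cut $f_-$ at $(y_0,x_0)$. The position map on $\Delta_-$ for the pair $(y_0,x_0)$ is $y\mapsto vb(y)$. So $b$ maps the panels of $\partial f_-$ into walls of roots in $v\Omega$, and their chambers are $L(v\Omega)$-accessible with respect to $b$.

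\emph{Claim 2: Let $P\in\partial f_+$, $Q\in\partial f_-$ and $(x,y)\in P\times Q$. Then $h(x,y)\geq N$ and $h(c_+,y)\geq N$. Moreover, $P^y=P^{y_0}$ and $Q^x=Q^{x_0}$.}

Take $A=L(\Omega)$ and $B=L(v\Omega)$ in Lemma~\ref{lem:product}. By Claim 1, the group $W_0$ fixes each root of $\Omega\cup v\Omega$, so it preserves $B$. Thus $\delta_*(x,y)=a(x)^{-1}zb(y)$ with $z\in W_0$.

Let $a(P)$ lie in the wall of $\omega$, and $b(Q)$ in the wall of $v\omega'$, where $\omega,\omega'\in\Omega$. Then $a(x)$ is within distance $1$ of $-\omega$. Both $b(y)$ and $zb(y)$ are within distance $1$ of $-v\omega'\subseteq\eta$. This gives $h(x,y)\geq d(\eta,\omega)-2\geq N$. Since $r_J\notin\omega$, it also gives $h(c_+,y)=\ell(b(y))\geq d(\eta,\omega)-1-\ell(r_J)\geq N$.

Two chambers $x',x''\in P^y$ have the same codistance to $y$, so $a(x'')\in W_0a(x')$. We also have $a(x'')\in\{a(x'),r_\omega a(x')\}$, and $r_\omega\notin W_0$. Hence $a$ is constant on $P^y$, and (T3) gives $P^y=P^{y_0}$. The argument for $Q$ is the same. This proves Claim 2.

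Define a cochain on $X$ by
\[ \sigma\bigl((x,y),(x',y)\bigr)=0,\qquad\sigma\bigl((x,y),(x,y')\bigr)=f_+(x)\bigl(f_-(y')-f_-(y)\bigr). \]
It sums to zero around triangles. Its sum around a square $\{x,x'\}\times\{y,y'\}$ is
\begin{equation}\label{eq:square}
\pm\bigl(f_+(x')-f_+(x)\bigr)\bigl(f_-(y')-f_-(y)\bigr).
\end{equation}

\emph{Claim 3: $\sigma$ has no potential on $X_0$.}

Let $k$ be the least height occurring in the sets $P\times Q$ with $P\in\partial f_+$ and $Q\in\partial f_-$. By \eqref{eq:square}, Lemma~\ref{lem:potential} applies. So a potential on $X_0$ would extend to $X_k$.

Choose $P$ and $Q$ realizing $k$. By Claim 2, the height is constant on $P^{y_0}\times Q^{x_0}$, and there it takes its minimum over $P\times Q$. So this set lies in $X_k$. By (C2), it contains a square for which \eqref{eq:square} is not zero. Thus $X_k$ has no potential, and Claim 3 follows.

Consider a closed path in $X_0$ along which $\sigma$ has non-zero sum. Neither $f_+$ nor $f_-$ can be constant along it. So it has vertices $(x,y')$ and $(x',y)$ such that $x$ lies in a panel of $\partial f_+$ and $y$ lies in a panel of $\partial f_-$. We have $h(x,y')=0$ and $h(x,y)\geq N$. Hence $y$ and $y'$ are at distance at least $N$, and the path has length at least $N$.

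So $\sigma$ defines a homomorphism $H_1(X_0,\ZZ)\to\ZZ$ which vanishes on all closed paths of length less than $N$. It is non-zero by Claim 3. Since $N$ was arbitrary, Lemma~\ref{lem:FP2} shows that $G$ is not of type $\FP_2$.

We turn to $U_+$, and measure heights in $\Delta_-$ by $h(c_+,\cdot)$. Let $k'\geq N$ be the least height of a chamber in a panel of $\partial f_-$, and let $Q$ be a panel realizing it. By (C2), $f_-$ takes different values at two chambers of $Q^{c_+}$. From each of them, a gallery of strictly decreasing height leads to the set $U_+c_-$ of chambers of height $0$. These galleries use no panel of $\partial f_-$, so $f_-$ is not constant on $U_+c_-$. Thus some two chambers of $U_+c_-$ cannot be joined by a gallery of height less than $N$.

If $U_+$ were generated by $g_1,\dots,g_n$, we could choose galleries from $c_-$ to the chambers $g_ic_-$. Their $U_+$-translates would connect $U_+c_-$ within bounded height. This is a contradiction for large $N$.
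\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
In case (a), choose $s,t$ with $m_{st}=\infty$, and take $J=\{s\}$ and $V=1$. Then $\Omega=\{\alpha_s\}$. In case (b), use Notation~\ref{not:heavy} and take $V=\ker\chi$. Then $\Omega$ is the set defined there. In case (c), take $J=\{s,t\}$ and $V=\langle U_{\alpha_s},U_{\alpha_t}\rangle$. Here $m=m_{st}\in\{4,6,8\}$ and $\Omega\subseteq\{\beta_2,\dots,\beta_{m-1}\}$. In each case $\Omega$ is exposed by Proposition~\ref{prop:exposed}, so Theorem~\ref{thm:notFP2} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{E}]
By \cite{AM97}, a $2$-spherical split Kac--Moody group over a finite field is finitely presented if none of its rank $2$ groups has type $B_2(2)$, $G_2(2)$ or $G_2(3)$. This proves sufficiency.

Conversely, if a label is infinite, or if all labels are finite and $q=2$, then Theorem~\ref{D}(a) or (b) applies. In the remaining case, $q=3$, all labels are finite, and some $m_{st}$ equals $6$. Let $a$ and $b$ be the short and the long simple root of this $G_2$. In characteristic $3$, the root groups of $a+b$ and $3a+b$ appear on the right-hand side of only one of Chevalley's relations between positive root groups, namely that for $[x_a(\lambda),x_b(\mu)]$. Their parameters there are $\pm\lambda\mu$ and $\pm\lambda^3\mu$.

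Since $\lambda^3=\lambda$ in $\FF_3$, there is a non-trivial homomorphism $U_{r_{\{s,t\}}}\to\FF_3$ which vanishes on all root groups except these two. So the simple root groups do not generate $U_{r_{\{s,t\}}}$, and Theorem~\ref{D}(c) applies with any third generator $r$.
\end{proof}

\end{document}
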